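\documentclass[11pt,twoside]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\newtheorem{satz}{Theorem}
\newtheorem{proposition}[satz]{Proposition}
\newtheorem{theorem}[satz]{Theorem}
\newtheorem{lemma}[satz]{Lemma}
\newtheorem{corollary}[satz]{Corollary}
\newtheorem{remark}[satz]{Remark}
\newenvironment{proof}{\par\noindent{\it Proof.} }{$\hfill\Box$\par\bigskip}
\def\eps{\varepsilon}
\def\a{\alpha}
\def\d{\delta}
\def\la{\lambda}
\def\o{\omega}
\def\G{\Gamma}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\E{\mathsf{E}}
\def\H{\mathsf{H}}
\def\Ex{{\mathbb E}\,}
\def\Pr{{\mathbb P}}

\title{On polynomial bounds in some sum--product questions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it \small
We prove an asymptotic formula for the number of solutions of $ac+b=d$ in the prime field $\F_p$,
where $a,d$ lie in arbitrary sets and $b,c$ lie in sets of size at least $p^\d$.
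The error term saves $p^{-\kappa}$ with $\kappa=\d^{O(1)}$, whereas the earlier methods give exponents which are exponentially small in $1/\d$.
The same polynomial dependence is obtained in \\
$\bullet~$ the Bourgain--Glibichuk--Konyagin estimate for exponential sums over subgroups of size $p^\d$, \\
$\bullet~$ multilinear exponential sums over $\d^{-O(1)}$ arbitrary sets of size $p^\d$, \\
$\bullet~$ the asymmetric sum--product theorem.
}

\section{Introduction}

Let $p$ be a prime and $e(x)=e^{2\pi ix/p}$.
The best known application of the sum--product phenomenon in $\F_p$ is the theorem of Bourgain, Glibichuk and Konyagin \cite{BGK}:
for any $\d>0$ there is $\kappa=\kappa(\d)>0$ such that every subgroup $\G\subseteq\F_p^*$ with $|\G|\ge p^\d$ satisfies
\begin{equation}\label{f:BGK}
\max_{\xi\neq0}\Big|\sum_{x\in\G}e(\xi x)\Big|\ll|\G|\,p^{-\kappa}\,.
\end{equation}
The quantitative proofs of (\ref{f:BGK}) apply a sum--product estimate about $1/\d$ times and lose a constant factor in $\kappa$ each time,
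see \cite{B_multi}, \cite{Garaev}, \cite{Sh_asym}, \cite{Sh} and the exposition \cite{Kowalski}.
The strongest bound in the literature is due to Shkredov \cite{Sh}, who obtained $\kappa=5\d\cdot2^{-7-2/\d}$,
as well as cancellation for $\log|\G|\ge(2+\eps)\log p/\log_2\log p$.

The related results on general sets have the same exponential loss.
For multilinear exponential sums over $r$ sets, the exponent of the saving is at most exponentially small in $r$ \cite{B_multi}, \cite{Garaev}, \cite{Sh},
and for sets of size $p^\d$ one needs $r\ge1/\d$.
In Bourgain's asymmetric sum--product theorem \cite{B_more} the explicit exponents of Shkredov \cite{Sh_asym} and Murphy \cite{Murphy} are of the form $2^{-O(1/\d)}$.
The sharp incidence theorem recently proved by Lewko \cite{Lewko} does not apply directly in this range, because there are too few lines.

The aim of this paper is to replace the exponential dependence by a polynomial one.
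Below $\d\in(0,1/2]$, and $C_*$ and all implied constants are absolute. In particular, $\d$ may depend on $p$.
Our main result is the following asymptotic formula.

\begin{theorem}\label{t:main}
Let $B\subseteq\F_p$, $C\subseteq\F_p^*$ and $|B|,|C|\ge p^\d$. Then for any sets $A,D\subseteq\F_p$ the number
$$
\mathcal I(A,B,C,D)=|\{(a,b,c,d)\in A\times B\times C\times D~:~ac+b=d\}|
$$
satisfies
$$
\mathcal I(A,B,C,D)=\frac{|A||B||C||D|}{p}+O\left(\sqrt{|A||D|}\,|B||C|\cdot p^{-\d^{C_*}}\right)\,.
$$
\end{theorem}

The first application is (\ref{f:BGK}) with $\kappa=\d^{C_*}$, and we obtain it for incomplete sums as well.

\begin{corollary}\label{c:BGK}
Let $g\in\F_p^*$ have order at least $T$, where $T\ge p^\d$ is an integer. Then
$$
\max_{\xi\neq0}\Big|\sum_{n=1}^Te(\xi g^n)\Big|\ll T\,p^{-\d^{C_*}}\,.
$$
In particular, (\ref{f:BGK}) holds with $\kappa=\d^{C_*}$.
\end{corollary}

Thus there is cancellation as soon as $\log|\G|\ge(\log p)^{1-c}$, where $c>0$ is an absolute constant.
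In fact, no multiplicative structure is required for a polynomial saving.

\begin{corollary}\label{c:multi}
Let $r\ge\d^{-C_*}$, let $A_1,\dots,A_r\subseteq\F_p^*$ have size at least $p^\d$, and let $\a_1,\dots,\a_r$ be complex weights bounded by one. Then
$$
\sum_{x_1\in A_1,\dots,x_r\in A_r}\a_1(x_1)\cdots\a_r(x_r)\,e(x_1\cdots x_r)\ll|A_1|\cdots|A_r|\cdot p^{-\d^{C_*}}\,.
$$
\end{corollary}

These results are derived from a statement in which the sets need not be comparable with $p$.

\begin{theorem}\label{t:asym}
Let $N\ge2$, $A,B,D\subseteq\F_p$ and $C\subseteq\F_p^*$. Suppose that $|B|,|C|\ge N^\d$ and $|A|,|D|\le\min\{N,pN^{-\d}\}$. Then
\begin{equation}\label{f:asym_I}
\mathcal I(A,B,C,D)\ll\sqrt{|A||D|}\,|B||C|\cdot N^{-\d^{C_*}}
\end{equation}
and
\begin{equation}\label{f:asym}
\max\{|A+B|,|AC|\}\gg|A|\cdot N^{\d^{C_*}}\,.
\end{equation}
\end{theorem}

The constant $C_*$ is effective but very large, and we do not compute it.
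In Theorems \ref{t:main} and \ref{t:asym} it cannot be less than $2$, see Remark \ref{r:sharp}, so a power of $\d$ is the correct form of the exponent.
Corollary \ref{c:multi} says nothing when $r$ is close to $1/\d$, which is the range treated in \cite{B_multi}, \cite{Sh}.

\bigskip

Let us describe the proof.
In Section \ref{sec:BSG} we show that a counterexample to (\ref{f:asym_I}) produces a set which is almost invariant under multiplication and has few long sums of products.
The usual tool here is the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.35]{TV}, which has an exponential loss.
We use instead an entropy variant with a weaker conclusion and polynomial losses. Its proof is related to the higher energies of \cite{SS}.

In Section \ref{sec:growth} we show, in three steps, that such a set cannot exist.
First, we find $y\neq0$ such that exponentially large integer multiples of $y$ are short sums of products.
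This relies on the integer polynomials constructed in Section \ref{sec:pol}.
Polynomials with few terms and a multiple root at $1$ were applied to real sum--product problems by Bush and Croot \cite{BC}.
Our substitute for the order of the real line is the fact that the ratios of our polynomials also have small numerators and denominators.
Second, the large integer multiples give an additive approximate group with very small doubling.
Here we condition on random linear forms to remove correlations, as in the pinning lemma \cite{RT}.
Third, we make this approximate group almost invariant under many dilations, which contradicts an incidence theorem.
The last step is in the spirit of Schlichting's theorem \cite{Schlichting}, and Lemma \ref{l:median} adapts the fibring and endgame argument of Gowers, Green, Manners and Tao \cite{GGMT}.
An incidence theorem is used just once.

\section{Notation}

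All logarithms are natural. Whenever a parameter $N$ is present, we put $L=\log N$.
For a positive integer $k$ we write $kA$ and $A^{(k)}$ for the $k$--fold sumset and product set of $A$, and $\la\cdot A$ denotes a dilate.
The energy $\E^+(A,B)$ is the number of solutions of $a+b=a'+b'$ with $a,a'\in A$, $b,b'\in B$, and $\E^\times(A,B)$ is its multiplicative analogue.
For $A\subseteq\F_p^*$ let $R_k(A)$ be the set of all sums of at most $k$ terms of the form
$$
\pm\frac{a_1\cdots a_6}{a'_1\cdots a'_6}\,,\qquad a_i,a'_i\in A\,.
$$

A Laurent polynomial has {\it degree} at most $S$ if its exponents lie in $[-S,S]$.
It has {\it size} at most $S$ if, in addition, the sum of the absolute values of its coefficients is at most $S$.
A Laurent polynomial of degree at most $S$ which is bounded by $S$ on the unit circle has size $O(S^2)$.
If $T$ has real coefficients, then $[T]$ is obtained by rounding each of them to a nearest integer.

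By $\H$ and $\mathsf I$ we denote Shannon entropy and mutual information. All random variables take finitely many values.
For random variables $Z,W$ in an abelian group put
$$
\partial(Z,W)=\H(W+Z)-\H(W)=\mathsf I(Z;W+Z)\ge0\,,
$$
where $Z$ and $W$ are taken to be independent. In the group $\F_p^*$ we write $\partial^\times$.
Inside $\H$ and $\partial$, a set stands for a uniformly distributed element of this set, independent of everything else.

\section{Preliminaries}

We need the incidence theorem of Stevens and de Zeeuw \cite{SZ}, in the form which follows from \cite[Lemma 12]{Sh}.

\begin{lemma}\label{l:inc}
Let $X,Y\subseteq\F_p$ and $|X|,|Y|\le Q$. The number of incidences between $X\times Y$ and any $n$ lines is
$O(Q^2n/p+Q^{5/4}n^{3/4}+n+Q^2)$.
\end{lemma}

Recall some facts from \cite[Chapter 2]{TV}. Let $K\ge2$.
A finite set $V=-V$ containing $0$ is a {\it $K$--approximate group} if $2V$ is covered by $K$ translates of $V$.
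The sum of a $K$--approximate group and a $K'$--approximate group is a $KK'$--approximate group.
By Ruzsa's covering lemma, any set $X$ is covered by at most $|X+W|/|W|$ translates of $W-W$.
The Balog--Szemer\'edi--Gowers theorem will be used in the following form.
If $|S_1|,|S_2|,|S_3|\le Q$ and $s_1+s_2\in S_3$ for at least $Q^2/K$ pairs $(s_1,s_2)\in S_1\times S_2$,
then $S_1-S_1$ contains a $K^{O(1)}$--approximate group of size at least $K^{-O(1)}Q$.

Taking the common refinement of several coverings, we see that
\begin{equation}\label{f:refine}
\begin{array}{c}
\mbox{if $X$ is covered by $n_i$ translates of $W_i$ for every $i$, then}\\
\mbox{$X$ is covered by $\prod_in_i$ translates of $\bigcap_i(W_i-W_i)$.}
\end{array}
\end{equation}
For $K$--approximate groups $V,W$ put $V\wedge W=2V\cap2W$. By (\ref{f:refine}) this is a $K^6$--approximate group.
An element of $V+W$ has at most $|V\wedge W|$ representations in $V+W$ and at least $|V\wedge W|$ representations in $3V+3W$. Hence
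\begin{equation}\label{f:modular}
|V||W|\le|V+W|\,|V\wedge W|\le K^4|V||W|\,.
\end{equation}
For a random approximate group $V$ put $\Delta(V)=\Ex\log(|V_1+V_2|/|V_1|)$, where $V_1,V_2,\dots$ are independent copies of $V$.

\begin{lemma}\label{l:median}
Let $V$ be a random $K$--approximate group. Then one of the random $K^{12}$--approximate groups
$$
S=V_1+V_2\,,\qquad I=V_1\wedge V_2\,,\qquad M=(V_1\wedge V_3)+(V_2\wedge V_4)
$$
has $\Delta\le\frac{18}{19}\Delta(V)+O(\log K)$.
\end{lemma}
\begin{proof}
We omit the terms $O(\log K)$.
Put $T=(V_1+V_2)\wedge(V_3+V_4)$. Then $M\subseteq T$. Let $h=\Ex\log|V|$ and $\gamma=\Ex\log(|T|/|M|)$.
By (\ref{f:modular}),
$$
\Ex\log|T|=h+\Delta(V)-\Delta(S)\,,\qquad\Ex\log|M|=h-\Delta(V)+\Delta(I)\,.
$$
Thus $\Delta(S)+\Delta(I)=2\Delta(V)-\gamma$.

Further, $V_1\wedge V_4\subseteq T$ and $M\subseteq2(V_2+V_3)$.
By the covering lemma, $V_1\wedge V_4$ is covered by $K^{O(1)}|T|/|M|$ translates of $V_2+V_3$.
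So the logarithm of the number of translates of $S$ needed to cover an independent copy of $I$ has expectation at most $\gamma$.
Take independent copies $I_1,\dots,I_4$ of $I$ and $S_1,S_2$ of $S$, and cover each $I_j$ by translates of $S_1\wedge S_2$, using (\ref{f:refine}). We get
$$
\Ex\log|I_1+I_2+I_3+I_4|\le\Ex\log|T|+8\gamma\,,
$$
that is, $\Delta(M)\le9\gamma$. It remains to note that $\min\{\Delta(V)-\gamma/2,\,9\gamma\}\le\frac{18}{19}\Delta(V)$.
\end{proof}

Now we turn to entropy, see \cite{Tao}, \cite[Appendix A]{GGMT}.
For independent variables one has $\H(Z)\le\H(W)+\partial(Z,W)$ and the Kaimanovich--Vershik inequality $\partial(Z,W+W')\le\partial(Z,W)$. Hence
\begin{equation}\label{f:triangle}
\partial(Z+Z',W)\le\partial(Z,W)+\partial(Z',W)\,,\qquad\partial(Z,W)\le\partial(Z,W')+\partial(W',W)\,.
\end{equation}
It also follows that $\partial(Z,S)\le\H(S)/K$ if $S$ is a sum of $K$ independent copies of $Z$.
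The Ruzsa triangle inequality gives
\begin{equation}\label{f:Ruzsa}
\H(Z-Z')\le\H(W)+\partial(Z,W)+\partial(Z',W)\,.
\end{equation}
Two independent copies of $Z$ coincide with probability at least $e^{-\H(Z)}$.
The next lemma allows us to add {\it dependent} variables.

\begin{lemma}\label{l:dependent}
Let $\H(W)\le L$ and $0<\eta\le1$. Let $Z_1,\dots,Z_k$ have an arbitrary joint distribution and $\partial(Z_i,W)\le\eta^2L$ for all $i$.
Then, for any choice of the signs,
$$
\partial(Z_1+\dots+Z_k,W)\le5k\eta L\,,\qquad\H(\pm Z_1\pm\dots\pm Z_k)\le\H(W)+5k\eta L\,.
$$
\end{lemma}
\begin{proof}
Let $S_i$ be a sum of $\lceil1/\eta\rceil$ copies of $Z_i$, all copies being independent of each other and of $(Z_1,\dots,Z_k)$.
Then $\partial(S_i,W)\le2\eta L$, so $\H(S_i)\le3L$ and $\partial(Z_i,S_i)\le3\eta L$.
Put $Z=\sum\pm Z_i$ and $S=\sum\pm S_i$. By the data processing inequality and subadditivity,
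$$
\partial(Z,S)\le\mathsf I\big((Z_i)_i;(S_i+Z_i)_i\big)\le\sum_i\partial(Z_i,S_i)\le3k\eta L\,.
$$
If all signs are positive, then $\partial(S,W)\le2k\eta L$ and we apply (\ref{f:triangle}).
In general, $\H(S)\le\H(W)+2k\eta L$ by (\ref{f:Ruzsa}), and this gives the second bound.
\end{proof}

\begin{lemma}\label{l:half}
Let $Y$ be a set and let $Z$ be a random variable with $\partial(Z,Y)\le\eta$.\\
$(a)~$ There is $Y'\subseteq Y$, $|Y'|\ge|Y|/2$, such that $\H(Y''+Z)\le\log|Y|+2\eta$ for all nonempty $Y''\subseteq Y'$.\\
$(b)~$ If $Z$ is a set, then there is $Z'\subseteq Z$, $|Z'|\ge|Z|/2$, such that $\partial(U,Y)\le2\eta$ for every random variable $U$ with values in $Z'$.
\end{lemma}
\begin{proof}
Let $\la$ be the distribution of $Y+Z$. The function $-\log(|Y|\la(y+z))$ is non--negative and has mean $\partial(Z,Y)$.
Let $Y'$ consist of those $y$ for which its mean over $z$ is at most $2\eta$, and define $Z'$ in the symmetric way.
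Now use Markov's inequality and the bound $\H(X)\le-\Ex\log\la(X)$, which holds for any random variable $X$.
\end{proof}

\section{On integer polynomials with a multiple root at one}
\label{sec:pol}

In all inequalities of this section $z$ lies on the unit circle.
By Taylor's formula, a polynomial $P$ of degree at most $d$ which has a root $\a$, $|\a|=1$, of multiplicity at least $h$ satisfies
\begin{equation}\label{f:Taylor}
|P(z)|\le\|P\|_1(d|z-\a|)^h\,,
\end{equation}
where $\|P\|_1$ is the sum of the absolute values of the coefficients.

If we allowed exponential size in the next theorem, then we could take $P_j=(1-z)^j$ and $U_{jl}=(1-z)^{l-j}$.

\begin{theorem}\label{t:pol}
For any $s\ge2$ there are polynomials $P_j,U_{jl}\in\Z[z]$, $1\le j\le l\le s$, of size $s^{O(1)}$ such that
$$
U_{jl}P_j=U_{jj}P_l\,,\qquad U_{jj}(1)=1\,,\qquad(1-z)^{l-j}\mid U_{jl}\,,
$$
and no $P_j$ vanishes identically modulo any prime.
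\end{theorem}
\begin{proof}
Put $\Pi_j=\prod_{i\le j}(1-z^i)$. Let $M$ be a sufficiently large constant multiple of $s^5$, and put $\rho=M^{-5}$, $d=2M^{12}$.
Distinct roots of unity of order at most $M$ are at distance at least $M^{-2}$ from each other.

\medskip
{\it Step 1. The weights.}
For $i\le s$ put $\tau_i(z)=1/n$ if $z$ is within distance $\rho$ of a root of unity whose order $n$ divides $i$, and put $\tau_i(z)=|1-z^i|$ otherwise.
Let $\sigma_j=\tau_1\cdots\tau_j$. Clearly,
\begin{equation}\label{f:tau}
|1-z^i|\le\tau_i(z)\,,\qquad\rho\le\tau_i(z)\le2\,.
\end{equation}
Let $\a$ have order $n\le M$ and $|z-\a|\le\rho$.
Then $\tau_i(z)/\tau_i(\a)=1+O(sM\rho)$, and hence
\begin{equation}\label{f:const}
1/2\le\sigma_j(z)/\sigma_j(\a)\le2\,.
\end{equation}
Since $\Pi_{n-1}(\a)=n$, we have $\sigma_j(\a)=|\Pi_r(\a)|$, where $r$ is the remainder of $j$ modulo $n$.
The algebraic integer $\Pi_r(\a)$ divides $n$.
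So the geometric mean of $\sigma_j$ over the roots of unity of order $n$ lies in $[1,n]$.

Let $\o$ be one of $\sigma_j$, $\sigma_j^{-1}$, and put $\|F\|=\sup_z|F(z)|/\o(z)$.
We claim that there is $F\in\Z[z]$ with
\begin{equation}\label{f:claim}
\deg F\le d\,,\qquad F(1)=1\,,\qquad\|F\|\le M^{O(1)}\,.
\end{equation}
This implies the theorem. Indeed, let $E_j$ and $F_j$ correspond to $\o=\sigma_j$ and $\o=\sigma_j^{-1}$, and put
$$
P_j=\Pi_jF_j\,,\qquad U_{jl}=E_jF_l\,\Pi_l/\Pi_j\,.
$$
By (\ref{f:tau}) these polynomials are bounded by $M^{O(1)}$ on the circle, and the other properties are clear.

Call $G\in\Z[z]$ {\it $\mu$--good} if for every real multiple $f$ of $G$ with $\deg f\le d$ there is $f_*\in G\,\Z[z]$ with $\deg f_*\le d$ and $\|f-f_*\|\le\mu$.

\medskip
{\it Step 2. There is an $M^{O(1)}$--good polynomial of degree at most $M$ which is divisible by $z-1$ and is a product of cyclotomic polynomials $\Phi_n$, $n\le M$.}
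If $\o=\sigma_j$, then $\|\Pi_j\|\le1$. So we can take $\pm\Pi_j$ and round the coefficients of $f/\Pi_j$.

Let $\o=\sigma_j^{-1}$.
To a vector $(c_n)\in\{0,1\}^M$ assign the sums $\sum_{n\equiv r\,(i)}c_nn^t$, where $0\le r<i\le s$ and $0\le t<2s$.
This collection of sums takes $\exp(O(s^4\log M))<2^M$ values.
Subtracting two vectors with the same sums, we find a polynomial $P$ of degree less than $M$, with coefficients $0,\pm1$, which is divisible by $\Pi_s^2$.
We may assume that $P(0)\neq0$.

The polynomials $P(z^c)$, $1\le c\le M$, are divisible by $\Pi_s^2$ as well. Put $G_c=P(z^c)/\Pi_j$.
If $z$ is within distance $\rho$ of a root of unity $\a$ of order $n\le j$, and $h=\lfloor j/n\rfloor$, then
$|\Pi_j(z)|/\sigma_j(z)\ge|z-\a|^h$, whereas by (\ref{f:Taylor})
$$
|P(z^c)|\le M(M^2|z-\a|)^{2h}\le M|z-\a|^h\,.
$$
For other $z$ one has $|\Pi_j(z)|=\sigma_j(z)$. Thus $\|G_c\|\le M$.

Let $G$ be the monic greatest common divisor of all $G_c$. It is divisible by $z-1$.
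If $G(\a)=0$, then $\a,\a^2,\dots,\a^M$ are roots of $P$, so $\a$ is a root of unity of order less than $M$.
Any real multiple of $G$ of degree at most $d$ can be written as $\sum_cA_cG_c$.
Reducing $A_2,\dots,A_M$ modulo $G_1$, we can assume that all summands have degree at most $d$.
Rounding the $A_c$, we see that $G$ is $M^{O(1)}$--good.

\medskip
{\it Step 3. Removing a factor.}
Let $G=\prod_{n\le M}\Phi_n^{h_n}$ be $\mu$--good, where $\deg G\le M$, $h_1\ge1$ and $G\neq z-1$.
Choose $n$ for which $nh_n$ is maximal, and put $h=h_n$, $G_0=G/\Phi_n$. Then $z-1$ still divides $G_0$.
We show that $G_0$ is $(\mu+4M^7)$--good.

Let $\a$ run over the roots of $\Phi_n$, and let $\la_\a$ be the absolute value of $G_0(z)/(z-\a)^{h-1}$ at $z=\a$.
By the choice of $n$, the polynomial $G$ divides $\Pi_{nh}$, and the quotient is coprime to $\Phi_n$.
The value of $\Pi_{nh}(z)/(z-\a)^h$ at $\a$ has modulus $n^{2h}h!\le M^{3h}$.
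It differs from the value of $G_0(z)/(z-\a)^{h-1}$ by the factor $\Phi'_n(\a)\cdot(\Pi_{nh}/G)(\a)$, which is a nonzero algebraic integer.
Hence the geometric mean of the $\la_\a$ is at most $M^{3h}$, and by Step 1 the geometric mean of the numbers
$$
t_\a=M^{3h+2}\o(\a)/\la_\a
$$
is at least $n$. Also $t_{\bar\a}=t_\a$, and the discriminant of $\Phi_n$ is at most $n^{\varphi(n)}$ in absolute value.
By Minkowski's theorem there is a nonzero $u\in\Z[z]$, $\deg u<\varphi(n)$, such that $|u(\a)|\le t_\a$ for all $\a$. Put
$$
b_\a(z)=\left(\frac{1+z/\a}{2}\right)^{M^{12}}\cdot\frac1n\sum_{t=0}^{n-1}(z/\a)^t\,,\qquad g=G_0\sum_\a u(\a)b_\a\,.
$$
The polynomial $g$ is real, and $g\equiv uG_0\pmod G$.
If $|z-\a|\le\rho$, then $|G_0(z)|\le2\la_\a\rho^{h-1}$, and (\ref{f:const}) gives
$$
|G_0(z)u(\a)b_\a(z)|/\o(z)\le4M^{3h+2}\rho^{h-1}\le4M^5\,.
$$
If $|z-\a|>\rho$, then $|b_\a(z)|\le e^{-M^2/8}$, while the remaining factors contribute $e^{O(M\log M)}$, by (\ref{f:tau}) and the bound $\la_\a\ge M^{-2M}$.
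Thus $\|g\|\le4M^6$.

Since $u$ is invertible modulo $\Phi_n$ over the reals, any real multiple $f$ of $G_0$ with $\deg f\le d$ is congruent modulo $G$ to $wg$,
where $w$ is a real polynomial and $\deg w<\varphi(n)$. Hence
$$
f=[w]uG_0+(w-[w])g+f_1\,,
$$
where $f_1$ is a real multiple of $G$ of degree at most $d$.
The first term lies in $G_0\Z[z]$, the second has norm at most $4M^7$, and the third can be approximated because $G$ is $\mu$--good.

\medskip
After at most $M$ applications of Step 3 we see that $z-1$ is $M^{O(1)}$--good.
Let $b=((1+z)/2)^{M^{12}}$. Since $\o(1)=1$, the estimates above give $\|b\|\le2$.
Approximate $1-b$ by $f_*\in(z-1)\Z[z]$. Then $F=1-f_*$ satisfies (\ref{f:claim}).
\end{proof}

Let $m\ge1$ and $S\ge2$. A real Laurent polynomial $T$ is called {\it $(m,S)$--concentrated} if $|T(z)|\le2^m$ everywhere, and $|T(z)|\le(2S)^{-m}$ for $|1-z|\ge1/(4S^2)$.

\begin{lemma}\label{l:bump}
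Let $U,V_1,V_2,\ldots\in\Z[z]$ have size at most $S$, where $U(1)=1$ and $(1-z)^m\mid V_l$.
Let $T$ be $(m,S)$--concentrated of degree at most $d$, $d\ge1$.
Then there is $Q\in\Z[z,z^{-1}]$ such that $[T]-QU$ and all $QV_l$ have size $(dmS)^{O(1)}$.
\end{lemma}
\begin{proof}
Put $W=1-U$, $T_1=T(1+W+\dots+W^{m-1})$ and $Q=[T_1]$.
It suffices to bound $T-T_1U=TW^m$ and $T_1V_l$ on the circle.
If $|1-z|<1/(4S^2)$, then $|W|\le1/4$ and $|V_l|\le4^{-m}S$ by (\ref{f:Taylor}).
For other $z$ use $|W|\le S+1$ and $|V_l|\le S$.
In both cases $|TW^m|\le1$ and $|T_1V_l|\le S$.
\end{proof}

\begin{lemma}\label{l:partition}
For any $m,S$ there is $n=(mS)^{O(1)}$ with the following property.
For every integer $\nu$, $|\nu|\le2^{m-1}$, there are $(m,S)$--concentrated $T_{q,r}$, $0\le r<q\le n$, of degree $(mS)^{O(1)}$ such that
$\nu-\sum_{q,r}z^r[T_{q,r}](z^q)$ has size $(mS)^{O(1)}$.
\end{lemma}
\begin{proof}
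Put $t=\lceil64S^4m\log(4S)\rceil$, $n=\lceil10\sqrt t\rceil$ and
$$
b(z)=\big((2+z+z^{-1})/4\big)^t=\big(1-|1-z|^2/4\big)^t\,.
$$
Then $b(z)\le(4S)^{-m}$ for $|1-z|\ge1/(4S^2)$.
By Dirichlet's theorem, for any $z$ there is $q\le n$ with $|1-z^q|\le2\pi/n$.
So $G(z)=\sum_{q\le n}b(z^q)$ takes values in $[1/2,n]$. Put
$$
f=\frac1n\sum_{0\le l<2nm}(1-G/n)^l\,.
$$
Then $0\le f\le2$ and $|1-fG|\le e^{-m}$.
For each $q$ write $f(z)=\sum_{0\le r<q}z^rf_{q,r}(z^q)$. Averaging over the $q$th roots of unity shows that $|f_{q,r}|\le2$.
The polynomials $T_{q,r}=\nu bf_{q,r}$ are $(m,S)$--concentrated, and $\sum_{q,r}z^rT_{q,r}(z^q)=\nu fG$ differs from $\nu$ by at most $1$.
\end{proof}

\section{On sums of products of almost invariant sets}
\label{sec:growth}

The aim of this section is to prove

\begin{proposition}\label{p:growth}
There is an absolute constant $C_0\ge1$ with the following property. Let $k=\lceil\d^{-C_0}\rceil$ and $\log N\ge k$.
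Let $A,Z\subseteq\F_p^*$ be nonempty sets such that
\begin{equation}\label{f:inv}
1\in Z\,,\qquad|Z|\ge N^\d\,,\qquad|AZ^{(k)}|\le N^{1/k}|A|\,.
\end{equation}
Then $|R_k(A)|>\min\{N,pN^{-\d}\}$.
\end{proposition}
\begin{proof}
Suppose that $|R_k(A)|\le\min\{N,pN^{-\d}\}$.
Call a number {\it moderate} if it is at most $\d^{-O(1)}$, where the exponent does not depend on $C_0$.
Finitely many such bounds occur, and we choose $C_0$ last. Thus $k$, $L$ and $p$ exceed all moderate numbers below.
We write $x\in\mathcal R_j$ if $x$ is a sum of a moderate number of elements of $\pm(A/A)^{(j)}$.
The bound for this number may change from line to line, but always $\mathcal R_j\subseteq R_k(A)$ for $j\le6$.

Choose $w_j\in AZ^{(k)}$, $1\le j\le\d k/2$, uniformly and independently.
A given $x\in Z$ satisfies $w_jx^{-j}\in A$ for all $j$ with probability at least $N^{-\d/2}$.
Fix the $w_j$ so that there are at least $N^{\d/2}$ such $x$, and divide these $x$ by one of them. We obtain a set $X$ with $1\in X$, $|X|\ge N^{\d/2}$ and
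\begin{equation}\label{f:powers}
\theta^j\in A/A\quad\mbox{ for all }\theta\in X/X\mbox{ and all moderate }|j|\,.
\end{equation}

\medskip
{\it Step 1. For any moderate $m$ there is $y\neq0$ such that $\nu y\in\mathcal R_4$ for all integers $\nu$ with $|\nu|\le2^{m-1}$.}

Let $s\ge2$ be moderate, and apply Theorem \ref{t:pol} with the parameter $sm$.
Let $S$ be the resulting bound for the sizes, and let $\mathcal E_{s,m}\subseteq\F_p$ consist of $1$ and the roots of all $P_j$.
Both $S$ and $|\mathcal E_{s,m}|$ are moderate.
Let $\theta\notin\mathcal E_{s,m}$ be a moderate power of an element of $X/X$.
By (\ref{f:powers}) the sums $\sum_{l\le s}P_{lm}(\theta)x_l$, $x_l\in X$, take at most $N$ values.
So for any $X'\subseteq X$ with $|X'|>N^{1/s}$ two different tuples from $X'$ give the same sum.
Let $j$ be the first place where they differ. Multiplying the equality of the sums by $U_{jm,jm}(\theta)/P_{jm}(\theta)$, we find distinct $x,x'\in X'$ with
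\begin{equation}\label{f:relation}
U(\theta)(x-x')=\sum_{l<s}V_l(\theta)y_l\,,\qquad y_l\in X-X\,,
\end{equation}
where $U$ and $V_l$ satisfy the assumptions of Lemma \ref{l:bump}. We use this observation twice.

First let $s=\lceil4/\d\rceil$. Take $n$ from Lemma \ref{l:partition} and put $s'=\lceil4n/\d\rceil$.
Choose $\theta_0\in X$ such that $\theta_0^q\notin\mathcal E_{s,m}$ for all $1\le q\le n$.
Choose greedily $X'\subseteq X$, $|X'|>N^{1/s}$, so that no ratio of distinct elements of $X'$ lies in $\mathcal E_{s',1}$.
For every $q\le n$ take $x_q,x'_q\in X'$ satisfying (\ref{f:relation}) with $\theta=\theta_0^q$, and put $\theta_q=x_q/x'_q$.
Multiply (\ref{f:relation}) by $Q(\theta)/x'_q$, where $Q$ is given by Lemma \ref{l:bump}. We obtain
\begin{equation}\label{f:first}
[T](\theta_0^q)\,(1-\theta_q)\in\mathcal R_2
\end{equation}
for every $(m,S)$--concentrated $T$ of moderate degree.

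Now use the parameters $s',1$ instead of $s,m$, and take $\theta=\theta_q\notin\mathcal E_{s',1}$.
The polynomials $1-U$ and $V_l$ are divisible by $1-z$, and the quotients have moderate size. So (\ref{f:relation}) gives $(x-x')/(1-\theta_q)\in\mathcal R_2$.
Hence a maximal subset of $X$ containing no such pair has at most $N^{1/s'}$ elements.
Assigning each element of $X$ to itself or to a partner in this subset, we split $X$ into at most $N^{1/s'}$ classes, and $(x-x')/(1-\theta_q)\in\mathcal R_2$ for any $x,x'$ from one class.
Since $N^{n/s'}<|X|$, some distinct $x,x'$ lie in the same class for all $q\le n$. Put $y=x-x'$.
By Lemma \ref{l:partition},
$$
\nu y=\sum_{q,r}\theta_0^r\,[T_{q,r}](\theta_0^q)(1-\theta_q)\cdot\frac{y}{1-\theta_q}+P(\theta_0)y\,,
$$
where $P\in\Z[z,z^{-1}]$ has moderate size.
The terms of the sum in (\ref{f:first}) have the form $\pm\theta_0^jx''/x'_q$, $x''\in X$, so the factor $\theta_0^r$ keeps it in $\mathcal R_2$. Thus $\nu y\in\mathcal R_4$.

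\medskip
{\it Step 2. Let $J$ be a sufficiently large moderate integer and $K=N^{1/\sqrt J}$.
There is a $K^{O(1)}$--approximate group $U_0$, contained in a dilate of $\mathcal R_5$, with $|U_0|\ge N^{\d/20}$.}

Now put $n=\lceil4J^3/\d\rceil$, and let $\mathbf x$ be a uniformly distributed element of $X^n$.
For $0\le i\le J$ let $\mu_i$ be the distribution of a sum of $2^i$ independent uniform vectors from $\{1,\dots,2n\}^n$.
By Step 1, for a suitable $y\neq0$ all the scalar products $c\cdot\mathbf x$ with $c$ in the support of some $\mu_i$ lie in $y^{-1}\cdot\mathcal R_5$.
In particular, they take at most $N$ values.

In one {\it round} we choose a new vector $c$ from each of $\mu_0,\dots,\mu_{J-1}$ and reveal $c$ and $c\cdot\mathbf x$.
Let $\mathcal F_t$ be the outcome of the first $t$ rounds. Put $h_{i,t}=\H(c\cdot\mathbf x\mid c,\mathcal F_t)$, where $c$ is a new vector with distribution $\mu_i$.
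These numbers lie in $[0,L]$ and do not increase with $t$.
Hence there is $t<J^2$ such that $h_{i,t}-h_{i,t+1}\le L/J$ for all $i<J$, and then there is $i<J$ such that $h_{i+1,t}-h_{i,t}\le L/J$.
Take independent $c,c'$ with distribution $\mu_i$, and put
$$
\xi_1=c\cdot\mathbf x\,,\qquad\xi_2=c'\cdot\mathbf x\,,\qquad\xi_3=\xi_1+\xi_2\,,\qquad\mathcal F=(c,c',\mathcal F_t)\,.
$$
Any two of the $\xi_j$ determine the third, $c+c'$ has distribution $\mu_{i+1}$, and $\H(\xi_1,\xi_2\mid\mathcal F)\ge h_{i,t}+h_{i,t+1}$. Therefore
\begin{equation}\label{f:pinning}
\mathsf I(\xi_j;\xi_l\mid\mathcal F)\le2L/J\,,\qquad j\neq l\,.
\end{equation}
A vector with distribution $\mu_i$ lies in a given hyperplane of $\F_p^n$ with probability at most $1/(2n)$.
So $n$ independent such vectors form a basis with probability at least $1/2$, and
$$
nh_{i,t}\ge\tfrac12\H(\mathbf x\mid\mathcal F_t)\ge\tfrac12(n\d/2-J^3)L\,.
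$$
Thus $\H(\xi_1\mid\mathcal F)\ge\d L/8$.

Let $\pi_j$ be the conditional probability, given $\mathcal F$, of the value taken by $\xi_j$, and define $\pi$ in the same way for the pair $(\xi_1,\xi_2)$.
We have $\Ex(\pi_j\pi_l/\pi)\le1$, so (\ref{f:pinning}) gives $\Ex|\log(\pi/\pi_j\pi_l)|\le2L/J+2\le4L/J$.
Hence with probability at least $1-12/\sqrt J$
\begin{equation}\label{f:density}
K^{-1}\le\pi/(\pi_j\pi_l)\le K\quad\mbox{ for all }j\neq l\,.
\end{equation}
Further, $\Ex\log(1/\pi_1)\ge\d L/8$ and $\Pr(\pi_1\le e^{-u}/N)\le e^{-u}$ for $u\ge0$.
It follows that $N^{-2}\le\pi_1\le N^{-\d/16}$ with probability at least $\d/20$.
By the pigeonhole principle, we can fix $\mathcal F$ and $q\le N^{-\d/16}$ so that (\ref{f:density}) and $q\le\pi_1\le Kq$ hold with probability at least $1/K$.
On this event $\pi_1,\pi_2,\pi_3\ge q/K^2$ and $\pi\le K^5q^2$.
Let $S_j$ be the set of the values of $\xi_j$ having probability at least $q/K^2$.
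Then $|S_j|\le K^2/q$, and at least $K^{-6}q^{-2}$ pairs from $S_1\times S_2$ have their sum in $S_3$.
The Balog--Szemer\'edi--Gowers theorem gives the required set $U_0\subseteq S_1-S_1$.

\medskip
{\it Step 3. The contradiction.}
Put $\eps=\d/1000$. Let $t$ now be the least integer with $(18/19)^t\le\eps$, and let $r=4^t$.
The numbers $r$ and $12^t$ are moderate and do not depend on $J$.

Starting with $U_1=\{0\}$, replace $U_1$ by $U_1+a^{-1}\cdot U_0$, $a\in A$, as long as this multiplies its size by more than $N^{\d/(40r)}$.
After a moderate number of steps $U_1$ lies in a dilate of $\mathcal R_6$, so there are at most $40r/\d$ steps.
At the end, for every $a\in A$ the set $U_0$ is covered by $N^{\d/(40r)}$ translates of $a\cdot(2U_1)$.
Put $U=4U_1$. This is a $K_1$--approximate group with $\log K_1\ll rL/(\d\sqrt J)$. By (\ref{f:refine}),
\begin{equation}\label{f:lower}
|a_1\cdot U\cap\dots\cap a_r\cdot U|\ge N^{\d/40}\quad\mbox{ for all }a_1,\dots,a_r\in A\,.
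\end{equation}

The random approximate group $a\cdot U$, where $a$ is uniform in $A$, has $\Delta\le L$.
Apply Lemma \ref{l:median} $t$ times. We obtain a random $K_1^{12^t}$--approximate group $V(\mathbf a)$, where $\mathbf a$ is uniform in $A^r$, such that
$\Delta(V)\le\eps L+O(12^t\log K_1)$.
It is built from the sets $a_i\cdot U$ by the operations $+$ and $\wedge$. Therefore $V(\la\mathbf a)=\la\cdot V(\mathbf a)$ and
$$
\bigcap_ia_i\cdot U\subseteq V(\mathbf a)\subseteq2^t\sum_ia_i\cdot U\,.
$$
The last set lies in a dilate of $\mathcal R_6$. Together with (\ref{f:lower}), this gives $N^{\d/40}\le|V(\mathbf a)|\le pN^{-\d}$.
Choose a moderate $J$ so large that $\Delta(V)\le2\eps L$ and $K_1^{12^t}\le N^\eps$.

By Markov's inequality there is a value $V'$ of $V$ such that
\begin{equation}\label{f:close}
|V(\mathbf a)+V'|\le N^{8\eps}\min\{|V(\mathbf a)|,|V'|\}
\end{equation}
for at least half of all $\mathbf a\in A^r$.
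Every line through the origin which meets $A^r$ contains at least $|Z|$ points of $(AZ)^r$.
By (\ref{f:inv}) there are at most $N^{r/k-\d}|A|^r$ such lines.
So one of them contains at least $N^{\d/2}$ points $\mathbf a$ with (\ref{f:close}).
In other words, there are a value $V''$ of $V$ and a set $\Lambda\subseteq\F_p^*$, $|\Lambda|\ge N^{\d/2}$, such that (\ref{f:close}) holds for all the sets $\la\cdot V''$, $\la\in\Lambda$.

Put $v=\max\{|V'|,|V''|\}$. Then $|V'|\ge N^{-8\eps}v$.
By (\ref{f:modular}), each of the lines $x\mapsto\la x+b$, $\la\in\Lambda$, $b\in V'$, contains at least $N^{-8\eps}v$ points of $2V''\times3V'$.
Lemma \ref{l:inc} with $Q=N^{2\eps}v$ gives
$$
N^{-20\eps}\ll v/p+|\Lambda|^{-1/4}+1/v\ll N^{-\d/40}\,.
$$
This is impossible because $20\eps=\d/50$ and $\d L$ is large.
\end{proof}

\section{An asymmetric variant of the Balog--Szemer\'edi--Gowers Theorem}
\label{sec:BSG}

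The next lemma holds in any abelian group. The loss in it is $\a^{O(m)}$, instead of the usual $\a^{O(2^m)}$.

\begin{lemma}\label{l:BSG}
Let $\E^+(Y,B)\ge\a|Y||B|^2>0$ and let $m\ge2$ be an integer. Then there are sets $Y'\subseteq Y$ and $Z$ such that
$$
|Y'|\ge\a|Y|/2\,,\qquad|Z|\ge\a^{2m}|B|/64\,,\qquad\partial(Z,Y')\le4m^{-1}\log|Y|\,.
$$
\end{lemma}
\begin{proof}
After a translation of $B$, the sets $Y_b=Y\cap(Y-b)$, $b\in B$, have average size at least $\a|Y|$.
Call a point of $Y^m$ bad if it lies in $Y_b^m$ for fewer than $\a^m|B|/8$ elements $b\in B$, and let $\beta_b$ be the number of bad points in $Y_b^m$.
The average of $|Y_b|^m-4\beta_b$ is at least $\a^m|Y|^m/2$.
So for some $Y'=Y_b$ we have $|Y'|^m\ge\a^m|Y|^m/2$, and at most a quarter of the points of $(Y')^m$ are bad.

Consider the cosets of the diagonal subgroup $\{(x,\dots,x)\}$.
The coset of a point which is not bad contains at least $\a^m|B|/8$ points of $Y^m$. Thus there are at most $8|Y|^m/(\a^m|B|)$ such cosets.
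Put $\tau=\a^{2m}|B|/64$. Those of them which contain fewer than $\tau$ points of $(Y')^m$ cover at most a quarter of $(Y')^m$.

Let $y_1,\dots,y_m$ be independent and uniform in $Y'$, and put $F_j=\bigcap_{i\le j}(Y'+y_1-y_i)$.
We have shown that $|F_j|\ge|F_m|\ge\tau$ with probability at least $1/2$.
Given the differences $y_i-y_1$, $i\le j$, the element $y_1$ is uniform in $F_j$. So $h_j=\Ex\log|F_j|$ is its conditional entropy, and
$$
h_j-h_{j+1}=\mathsf I(y_1;y_{j+1}-y_1\mid y_2-y_1,\dots,y_j-y_1)=\Ex\partial(-F_j,Y')\,.
$$
For some $j<m$ this is at most $\log|Y|/(m-1)$. A suitable value of $-F_j$ is the required set $Z$.
\end{proof}

\begin{proposition}\label{p:reduction}
There is an absolute constant $C_1$ with the following property. Let $k\ge1/\d$ be an integer, $\kappa=k^{-C_1}$ and $\log N\ge1/\kappa$.
Let $B\subseteq\F_p$ and $C,Y\subseteq\F_p^*$, where $|B|,|C|\ge N^\d$ and $1\le|Y|\le N$. Suppose that for all $Y'\subseteq Y$
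\begin{equation}\label{f:energies}
\frac{\E^+(Y',B)}{|B|^2}\ge N^{-\kappa}\frac{|Y'|^2}{|Y|}\,,\qquad\frac{\E^\times(Y',C)}{|C|^2}\ge N^{-\kappa}\frac{|Y'|^2}{|Y|}\,.
\end{equation}
Then there are nonempty sets $A,Z\subseteq\F_p^*$ such that
$$
1\in Z\,,\quad|Z|\ge N^{\d/2}\,,\quad|AZ^{(k)}|\le N^{1/k}|A|\,,\quad|R_k(A)|\le N^{1/k}|Y|\,.
$$
\end{proposition}
\begin{proof}
The letter $\eps$ denotes various quantities of the form $k^{O(1)}\kappa^c$, where $c>0$ and the implied constant are absolute and do not depend on $C_1$.
We choose $C_1$ last, so $\eps$ is smaller than any fixed power of $1/k$ which we need.

\medskip
{\it Step 1. Two applications of Lemma \ref{l:BSG}.}
Apply the lemma to $Y,C$ in the group $\F_p^*$, with the parameter $\lceil\kappa^{-1/2}\rceil$, and then use Lemma \ref{l:half} $(b)$.
We find $Y'\subseteq Y$ and $Z$ such that $|Y'|\ge N^{-\eps}|Y|$, $|Z|\ge N^{\d/2}$ and $\partial^\times(U,Y')\le\eps L$ for every $U$ with values in $Z$.
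After a dilation, $1\in Z$.
A uniform element of $Z^{(r)}$ is a product of $r$ dependent elements of $Z$.
So Lemma \ref{l:dependent} gives $\partial^\times(Z^{(r)},Y')\le\eps L$, and in particular $|Z^{(r)}|\le N^2$, for all $r\le10^5k^3$.
By the pigeonhole principle we can choose $G'=Z^{(r')}$, $r'\le100k^2$, and then $G=Z^{(r)}$, $r\le100kr'$, so that
\begin{equation}\label{f:Folner}
|G'Z^{(k)}|\le N^{1/(50k)}|G'|\,,\qquad|GG'|\le N^{1/(50k)}|G|\,.
\end{equation}
Replacing $Y'$ by the subset from Lemma \ref{l:half} $(a)$, we can assume that
\begin{equation}\label{f:mult}
\H(Y''G)\le\log|Y|+\eps L\quad\mbox{ for all nonempty }Y''\subseteq Y'\,.
\end{equation}
Now apply Lemma \ref{l:BSG} to $Y',B$ in the additive group, with the same parameter.
We get $Y_0\subseteq Y'$ and a set $W_0$ such that $|Y_0|\ge N^{-\eps}|Y|$, $|W_0|\ge N^{\d/2}$ and $\partial(W_0,Y_0)\le\eps L$.

\medskip
{\it Step 2. Twelve layers.}
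Put $m=(200k^3)^2$, and let $\mu$ be the distribution of the ratio of two independent uniform elements of $G$.
For $l=1,\dots,12$ we construct sets $Y_l\subseteq Y_0$, $A_l\subseteq\F_p^*$ and random variables $W_l$ such that
\begin{equation}\label{f:layers}
\begin{array}{c}
|Y_l|\ge N^{-\eps}|Y|\,,\qquad\mu(A_l)\ge N^{-\eps}\,,\qquad\partial(W_l,Y_l)\le\eps L\,,\\[1mm]
\partial(uW_{l-1},W_l)\le L/m\quad\mbox{ for all }u\in A_l\,.
\end{array}
\end{equation}
Suppose that $Y_{l-1},W_{l-1}$ are given. By Lemma \ref{l:half} $(a)$ there is $Q\subseteq Y_{l-1}$, $|Q|\ge N^{-\eps}|Y|$, such that
\begin{equation}\label{f:add}
\H(Q'+W_{l-1})\le\log|Y|+\eps L\quad\mbox{ for all nonempty }Q'\subseteq Q\,.
\end{equation}
By (\ref{f:mult}), for independent uniform $y,y'\in Q$ and $g,g'\in G$ we have $\Pr(yg=y'g')\ge N^{-\eps}/|Y|$.
So the average of $\mu\{u:y\in u\cdot Q\}$ over $y\in Q$ is at least $2\a$, where $\a=N^{-\eps}$.
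Let $Q_0$ be the set of $y\in Q$ for which this measure is at least $\a$. Then $|Q_0|\ge\a|Q|$. Put $\Sigma_0=0$.

Having a set $Q_i\subseteq Q_0$ and a random variable $\Sigma_i$, call $u$ admissible if $|Q_i\cap u\cdot Q|\ge\a|Q_i|/2$.
The admissible $u$ have $\mu$--measure at least $\a/2$.
If $\partial(uW_{l-1},\Sigma_i)>L/m$ for some admissible $u$, then put
$$
Q_{i+1}=Q_i\cap u\cdot Q\,,\qquad\Sigma_{i+1}=\Sigma_i+uW_{l-1}\,,
$$
with an independent copy of $W_{l-1}$. Otherwise stop.

Clearly, $\H(\Sigma_i)\ge iL/m$. On the other hand, for $i\le2m$ we have $|Q_i|\ge N^{-\eps}|Y|$.
If $u$ was used in one of the first $i$ steps, then $u^{-1}\cdot Q_i\subseteq Q$, and (\ref{f:add}) gives $\partial(uW_{l-1},Q_i)\le\eps L$.
Hence $\partial(\Sigma_i,Q_i)\le\eps L$ and $\H(\Sigma_i)<2L$.
So the process stops at some $i<2m$. Put $Y_l=Q_i$, $W_l=\Sigma_i$, and let $A_l$ be the set of admissible $u$. Then (\ref{f:layers}) holds.

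\medskip
{\it Step 3. The set $A$.}
For each $l$ we can fix $g_l\in G$ so that the set
$$
D_l=\{g\in G~:~(g/g_l)^{(-1)^l}\in A_l\}
$$
has at least $N^{-\eps}|G|$ elements. Choose $w_1,\dots,w_{12}\in GG'$ uniformly and independently, and put
$$
A=\{a\in G'~:~w_l/a\in D_l\mbox{ for all }l\}\,.
$$
By (\ref{f:Folner}), for some choice of the $w_l$ we have $|A|\ge N^{-12/(50k)-\eps}|G'|$, and then $|AZ^{(k)}|\le N^{1/k}|A|$.

Six of the sets $A_l$ contain a dilate of $A$, and the other six contain a dilate of $A^{-1}$.
So there is $w\neq0$ such that $w\cdot(A/A)^{(6)}\subseteq A_1\cdots A_{12}$.
The quantity $\partial$ does not change if both arguments are multiplied by the same nonzero constant. Thus (\ref{f:layers}) and (\ref{f:triangle}) give
$$
\partial(wcW_0,Y_{12})\le13L/m\quad\mbox{ for all }c\in(A/A)^{(6)}\,.
$$
Let $x_1,\dots,x_{4k}$ be independent and uniform in $W_0$, and let $\rho_1,\dots,\rho_{4k}\in R_k(A)$.
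Then $w\sum_i\rho_ix_i$ is a sum of at most $4k^2$ terms $\pm wcx_i$. By Lemma \ref{l:dependent} its entropy is at most $\log|Y|+L/(2k)$.
Hence, for independent copies $x'_i$,
$$
\Pr\Big(\sum_i\rho_i(x_i-x'_i)=0\Big)\ge N^{-1/(2k)}|Y|^{-1}\,.
$$
The average of the left--hand side over all $\rho_i\in R_k(A)$ is at most $|W_0|^{-4k}+|R_k(A)|^{-1}$.
Since $|W_0|^{-4k}\le N^{-2}$, we get $|R_k(A)|\le N^{1/k}|Y|$.
\end{proof}

\section{The asymptotic formula and exponential sums}

Theorem \ref{t:asym} is trivial for $\log N\le\d^{-C_*}$, and the other results are trivial for $\log p\le\d^{-C_*}$.
So we assume that $\log N$ and $\log p$ exceed any fixed power of $1/\d$ which we need.
It suffices to obtain each bound with some exponent $\d^{O(1)}$.

\bigskip

{\it The proof of Theorem \ref{t:asym}.}
Let $k=\lceil(\d/4)^{-C_0}\rceil$, take $\kappa=\d^{O(1)}$ from Proposition \ref{p:reduction}, and put $\a=N^{-\kappa/7}$, $v=\max\{|A|,|D|\}$.
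Let $f(y)$ be the proportion of $c\in C$ with $y/c\in A$, and let $g(y)$ be the proportion of $b\in B$ with $y+b\in D$.
Then $\sum f=|A|$ and $\sum g=|D|$. Suppose that
$$
\frac{\mathcal I(A,B,C,D)}{|B||C|}=\sum_yf(y)g(y)>\a\sqrt{|A||D|}\,.
$$
The sum is at most $\min\{|A|,|D|\}$. Hence this minimum exceeds $\a^2v$, and so does the sum.
It follows that at least $\a^2v/2$ elements $y$ satisfy $f(y),g(y)\ge\a^2/4$.
In particular, $v\ge\a^2|B|/4$, so $\a^2v$ is large. Take a set $Y$ of nonzero such elements with $\a^2v/4\le|Y|\le v$.
For $Y'\subseteq Y$ the Cauchy--Schwarz inequality gives
$$
\E^+(Y',B)\ge\frac{(\a^2|Y'||B|/4)^2}{|D|}\ge\frac{\a^6}{64}\cdot\frac{|Y'|^2|B|^2}{|Y|}\,,
$$
and the same bound, with $|C|$ in place of $|B|$, holds for $\E^\times(Y',C^{-1})$. Thus (\ref{f:energies}) holds for $Y,B,C^{-1}$.
Proposition \ref{p:reduction} gives sets $A_*,Z$ which satisfy (\ref{f:inv}) with the parameters $N^2$, $\d/4$, and
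$$
|R_k(A_*)|\le N^{1/k}v\le\min\{N^2,pN^{-\d/2}\}\,.
$$
This contradicts Proposition \ref{p:growth}, and (\ref{f:asym_I}) follows.

To prove (\ref{f:asym}), we may assume that $|A+B|,|AC|\le N^{\d/2}|A|$.
Then we apply (\ref{f:asym_I}), with the parameters $N^2$, $\d/4$, to $\mathcal I(AC,B,C^{-1},A+B)\ge|A||B||C|$.
$\hfill\Box$

\bigskip

{\it The proof of Theorem \ref{t:main}.}
Let $b\in B$ and $c\in C$ be independent and uniform, and put $(\mathcal TF)(x)=\Ex F(cx+b)$.
Then $\mathcal I(A,B,C,D)=|B||C|\langle1_A,\mathcal T1_D\rangle$.
So it suffices to prove that $\la\le p^{-\d^{O(1)}}$, where $\la$ is the largest eigenvalue of $\mathcal P=\mathcal T\mathcal T^*$ on the functions with zero sum.
The operators $\mathcal T,\mathcal T^*$ preserve probability distributions and do not increase the $L_2$--norm.

Let $F$ be a probability distribution with $\|F\|_2^2\ge p^{-1+\d/2}$, and put $G=\mathcal T^*F$.
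The parts of $F$ and $G$ where the values do not exceed $p^{-1+\d/4}$ have norm at most $p^{-\d/8}\|F\|_2$.
The remaining parts split into $O(\log p)$ dyadic level sets, each of size at most $p^{1-\d/4}$.
Applying (\ref{f:asym_I}) with the parameters $p$, $\d/4$ to these sets, we obtain
$$
\|\mathcal PF\|_2^2\le\|G\|_2^2=\langle F,\mathcal TG\rangle\le p^{-\eta}\|F\|_2^2
$$
for some $\eta=\d^{O(1)}$. Hence, with $l=\lceil1/\eta\rceil$,
\begin{equation}\label{f:flat}
\|\mathcal P^l1_{\{0\}}\|_2^2\le p^{-1+\d/2}\,.
\end{equation}

Put $(\mathcal Mf)(\xi)=\Ex f(c\xi)$ and $\beta(\xi)=\Ex e(-b\xi)$.
The Fourier transform turns $\mathcal T^*$ into $\beta\mathcal M$, and $\mathcal P$ into the matrix $\mathcal M^*|\beta|^2\mathcal M$, which has non--negative entries.
So $\la$ has a non--negative eigenvector $f$ on $\F_p^*$ with $\|f\|_2=1$.
By Young's inequality, $\la\le\|\mathcal Mf\|_2^2\le\|f\|_1^2/|C|$.
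The scalar product of $f$ with the Fourier transform of $\mathcal P^l1_{\{0\}}$ is $\la^l\|f\|_1$.
By the Parseval identity and (\ref{f:flat}),
$$
\la^{2l+1}|C|\le\la^{2l}\|f\|_1^2\le p^{\d/2}\,.
$$
Thus $\la\le p^{-\d/(4l+2)}$, as required.
$\hfill\Box$

\bigskip

{\it The proof of Corollary \ref{c:multi}.}
A probability distribution with atoms at most $3p^{-\d}$ is a convex combination of uniform distributions on sets of size $\lceil p^{\d/2}\rceil$.
So, by the previous proof, there is $\kappa=\d^{O(1)}\le1/2$ such that the Fourier transform $\psi$ of any such distribution satisfies
\begin{equation}\label{f:operator}
\sum_{\xi\neq0}|\psi(\xi)|^2\,\Big|\frac1{|A_j|}\sum_{x\in A_j}f(x\xi)\Big|^2\le p^{-2\kappa}\sum_{\xi\neq0}|f(\xi)|^2
\end{equation}
for all $f$ and $j$.

The function $\a_1/|A_1|$ on $A_1$ is a linear combination, with bounded coefficients, of three probability distributions with atoms at most $3p^{-\d}$.
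Namely, take the distributions proportional to $1$, $2+{\rm Re}\,\a_1$ and $2+{\rm Im}\,\a_1$.
Let $x_1,x'_1$ have one of these distributions, let $x_j$ be uniform in $A_j$ for $j\ge2$, and let all these variables be independent. Put
$$
\psi_j(\xi)=\Ex e\big(-\xi(x_1-x'_1)x_2\cdots x_j\big)\ge0\,,\qquad M_j=\sum_{\xi\neq0}\psi_j(\xi)^{2j}\,.
$$
By the Cauchy--Schwarz inequality, it suffices to estimate $\psi_r(1)$.
We have $\psi_{j+1}(\xi)=\Ex\psi_j(x_{j+1}\xi)$, and so $\psi_{j+1}(\xi)^j\le\Ex\psi_j(x_{j+1}\xi)^j$.
Now (\ref{f:operator}) with $\psi=\psi_{j+1}$ and $f=\psi_j^j$ gives $M_{j+1}\le p^{-2\kappa}M_j$.
Hence $\psi_r(1)^{2r}\le p^{1-2\kappa(r-1)}$, and $\psi_r(1)\le p^{-\kappa/2}$ for all $r\ge2/\kappa$.
$\hfill\Box$

\bigskip

{\it The proof of Corollary \ref{c:BGK}.}
Put $h=\lceil\sqrt T\rceil$, and let $r=\d^{-O(1)}$ be admissible in Corollary \ref{c:multi} with the parameter $\d/2$. Then
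$$
\sum_{n\le T}e(\xi g^n)=h^{1-r}\sum_{n\le T}\ \sum_{n_2,\dots,n_r\le h}e(\xi g^n\,g^{n_2}\cdots g^{n_r})+O(rh)\,.
$$
Corollary \ref{c:multi} applies to the multiple sum, and $rh\le Tp^{-\d/4}$.
$\hfill\Box$

\begin{remark}\label{r:sharp}
{\rm
The following example is a version of a construction of Klawe, see \cite[Section 2]{Murphy}.
Let $q$ be the product of the first $k$ primes and $Q=q^k$, where $k$ is maximal subject to $Q^6<p$. Then $k\gg\sqrt{\log p/\log\log p}$.
Let $C$ be the set of divisors of $q$, and put
$$
B=\{Q,2Q,\dots,Q^2\}\,,\qquad A=\{g(Q^4+j)~:~g\mid q^{k-1},\ 0\le j<Q^2\}\,.
$$
Then $|A|=k^kQ^2\le\sqrt p$ and $|B|,|C|\ge2^k$, but $|A+B|\le2|A|$ and $|AC|\le(1+1/k)^k|A|$.
Here $\d\gg(\log p\cdot\log\log p)^{-1/2}$. Thus (\ref{f:asym}) is false for any $C_*<2$, and so is Theorem \ref{t:main}, applied to the sets $AC,B,C^{-1},A+B$.
We do not know whether these results hold for every $C_*>2$ and all sufficiently small $\d$.
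}
\end{remark}

\end{document}
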